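\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Law}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{Rate of convergence to the non-equilibrium steady state\\ for anharmonic chains with memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
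\maketitle

\begin{abstract}
We study a chain of anharmonic oscillators in contact with Gaussian heat baths at different temperatures. Each bath acts through a correlated noise and a retarded friction. Its memory kernel need not have a finite-dimensional Markovian representation and need not be integrable. We prove that there is a unique stationary solution and that solutions converge to it in total variation on path space. When the kernels decay like $t^{-\alpha}$, for any $\alpha>0$, the rate is $t^{-v+o(1)}$ with $v=\max(\alpha/2,\alpha-1/2)$, and this exponent is exact. This settles the non-equilibrium relaxation problem for the non-Markovian Langevin equation, recorded as open by Hairer \cite{H}, for a class of chains which contains the Fermi--Pasta--Ulam chain with fixed ends. For fractional baths with Hurst parameter $H\in(1/2,1)$, the exponent is $1-H$.
\end{abstract}

\noindent\textit{Keywords:} Stochastic dynamics with memory; Generalized Langevin equation; Non-equilibrium steady state; Rate of convergence; Total variation distance; Fractional Brownian motion.

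\section{Introduction}

The ergodic theory of dynamics driven by a noise with memory has grown out of the work of Hairer \cite{H}, who obtained polynomial rates of convergence for equations with additive fractional noise by a coalescent coupling. The method was extended to multiplicative noise in \cite{FP,DPT}. Varvenne \cite{V} developed it for recursions driven by a general stationary Gaussian sequence, and expressed the rate through the decay of the memory. Faster rates were obtained in \cite{PR,LS} when the drift has no or only weak repulsive regions, and bounded stationary forces are treated in \cite{GK}. In these works, the memory lies in the noise only.

In statistical mechanics, a correlated noise always comes with a retarded friction. Eliminating a harmonic heat bath at temperature $T$ leads to the generalized Langevin equation
\begin{equation}\label{eq:GLE}
\ddot q(t)=-\nabla U(q(t))-\int_0^tK(t-s)\dot q(s)\,ds+\dot Z(t),\qquad \E[\dot Z(t)\dot Z(s)]=TK(|t-s|).
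\end{equation}
At a single temperature, the Gibbs measure is invariant, and Jak\v si\'c and Pillet \cite{JP} proved return to equilibrium for a general class of baths. With several temperatures, no invariant measure is known beforehand. The introduction of \cite{H} names \eqref{eq:GLE} as a motivation for the theory, and points out that its relaxation out of equilibrium is an open problem.

Two special situations are well understood. Harmonic systems can be solved explicitly \cite{SL}. For anharmonic chains, Eckmann, Pillet and Rey-Bellet \cite{EPR1,EPR2}, Eckmann and Hairer \cite{EH}, and Rey-Bellet and Thomas \cite{RT} constructed the steady state and proved convergence. They use kernels with a rational Fourier transform, such as $e^{-t}$, for which the system reduces to a finite-dimensional diffusion. This excludes the kernels $K(t)\asymp t^{-\alpha}$ of viscoelastic media and proteins \cite{Kou}. For such kernels, even one particle in one bath is only partly understood. Uniqueness of the stationary solution was proved for $\alpha>1$ in \cite{GHMN} and for $\alpha>1/2$ in \cite{HMN}. For non-convex potentials, we know of no uniqueness result when $\alpha\leqslant1/2$ and of no sharp rate.

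In this paper, we treat anharmonic chains of any length, with arbitrary positive temperatures and any $\alpha>0$. Our main theorem gives existence and uniqueness of the stationary solution. It also shows that the law of the whole future of the process converges in total variation at the rate $t^{-v+o(1)}$, where
\[
v=\alpha/2\quad\text{if }\alpha\leqslant1,\qquad v=\alpha-1/2\quad\text{if }\alpha\geqslant1 .
\]
The matching lower bound holds for every chain in our class and almost every initial condition.

Let us describe the two parts of the proof. The first is a bound on the energy. We have no Gibbs measure and no Lyapunov function, and a bath may give energy back long after absorbing it. We multiply the energy balance by a slowly varying weight, which almost commutes with the friction. The dissipation is then bounded below by the high-energy rescaling of \cite{RT}. The result is a pathwise bound in terms of time averages of the noise.

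The second part is a coupling, organized in three steps as in \cite{H,V}. Step 1 sticks the two states together. It uses the controllability argument of \cite{EPR2} and a feedback taken from control theory \cite{GaKu,SWHK}. Step 2 keeps them together by shifting the noise so as to cancel the difference of the memories, an idea which also appears in \cite{BM,HMN}. In \cite{H,V}, Step 3 is a long wait, during which the effect of a failed trial on the noise fades, and this lowers the exponent. Here we extract from the noise independent Markovian components on dyadic time scales, in the spirit of the usual representations of power laws by sums of exponentials \cite{GHMN}. Each scale of the memory is cancelled by its own component. A failed trial then leaves no trace in these components, and the coupling reaches the exact exponent.

The setting and the main result, Theorem \ref{thm:main}, are given in the next section, which ends with an outline of the proof.

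\section{Setting and main results}

\subsection{Notations}

The canonical basis of $\R^n$ is $(e_i)$. The law of a random variable is denoted by $\Law(\cdot)$, and $\|\mu-\mu'\|_{TV}=\sup_A|\mu(A)-\mu'(A)|$. We write $X_{t+\cdot}$ for the path $(X(t+s))_{s\geqslant0}$. The letters $c,C$ denote positive constants which may change from line to line. For a kernel $K$ on $(0,\infty)$, we set
\[
K*p(t)=\int_0^\infty K(s)p(t-s)\,ds,\qquad \hat K(\omega)=2\int_0^\infty K(t)\cos(\omega t)\,dt,
\]
where the second integral may be improper. We fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and put $K^\flat=\chi K$ and $K^\sharp=(1-\chi)K$.

\subsection{Dynamical system and stationary solutions}

The state of the chain is $X=(q,p)\in\R^n\times\R^n$, with $n\geqslant1$. Its energy is
\[
\En=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_{i=1}^nU_i(q_i)+\sum_{i=1}^{n-1}V_i(q_{i+1}-q_i).
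\]
Baths are attached to a set of sites $\B\subset\{1,\dots,n\}$ which contains $1$. The standard case is $\B=\{1,n\}$. The equations of motion are
\begin{equation}\label{eq:sys}
dq=p\,dt,\qquad dp=-\nabla U(q)\,dt+\sum_{b\in\B}e_b\big(dZ_b(t)-F_b(t)\,dt\big),
\end{equation}
with the friction forces
\begin{equation}\label{eq:F0}
F_b(t)=\int_0^tK_b(t-s)p_b(s)\,ds .
\end{equation}
The $Z_b$ are independent centered continuous Gaussian processes on $\R$, with stationary increments and $Z_b(0)=0$. The noise $\dot Z_b$ has spectral density $T_b\hat K_b$, that is,
\[
\E\Big|\int g\,dZ_b\Big|^2=\frac1{2\pi}\int T_b\hat K_b(\omega)\Big|\int g(t)e^{-i\omega t}dt\Big|^2d\omega .
\]
The temperatures $T_b>0$ are arbitrary. We even allow $T_b$ to be an even function of $\omega$ lying between two positive constants, which covers several baths acting on one site. We denote by $X^x$ the solution with $X^x(0)=x$.

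For a trajectory defined on $\R$, the friction is integrated from $-\infty$. It is defined, after an integration by parts, by
\begin{equation}\label{eq:Fstat}
F_b=K_b^\flat*p_b+\dot K_b^\sharp*q_b .
\end{equation}

\begin{dfn}\label{def:stat}
A stationary solution is a continuous process $(X(t))_{t\in\R}$, jointly stationary with the increments of $Z$, which satisfies $\E|q(0)|<\infty$, \eqref{eq:sys} and \eqref{eq:Fstat}, and which is non-anticipating: for each $t$, the conditional law of $(X(s))_{s\leqslant t}$ given $Z$ depends only on the increments of $Z$ before $t$.
\end{dfn}

This is the counterpart of the invariant distributions of \cite{H,V}.

\subsection{Assumptions and general theorem}

We begin with the memory.

\medskip
\noindent\textbf{Hypothesis} $(\mathbf{H_{poly}})$: Each $K_b$ is smooth on $(0,\infty)$ and integrable on $(0,1)$. There exist $\alpha_b>0$ and $\nu>0$ such that
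\begin{itemize}
\item $|K_b^{(l)}(t)|\leqslant C_l\,t^{-\alpha_b-l}$ for all $t\geqslant1$ and $l\geqslant0$;
\item $c|\omega|^{-\nu}\leqslant\hat K_b(\omega)\leqslant C|\omega|^{-\nu}$ for $|\omega|\geqslant1$;
\item $\hat K_b(\omega)\geqslant c|\omega|^{-(1-\alpha_b)_+}$ for $0<|\omega|\leqslant1$.
\end{itemize}

The next assumption concerns the potentials.

\medskip
\noindent\textbf{Hypothesis} $(\mathbf{H_1})$: The $U_i$ and $V_i$ are smooth and $V_i''>0$. There is $k\geqslant2$ such that, as $|y|\to\infty$,
\[
\frac{V_i'(y)}{y|y|^{k-2}}\to\mu_i>0,\qquad\frac{U_i'(y)}{y|y|^{k-2}}\to\lambda_i\geqslant0,
\]
and the $\lambda_i$ are not all zero.

\medskip
If $k>2$, the chain oscillates fast at high energy, so the baths have to couple to high frequencies.

\medskip
\noindent\textbf{Hypothesis} $(\mathbf{H_2})$: Either $k=2$, or both $\nu\leqslant2$ and $(k-2)\nu<k+2$.

\begin{thm}\label{thm:main}
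Assume $(\mathbf{H_{poly}})$, $(\mathbf{H_1})$ and $(\mathbf{H_2})$. Set $\alpha=\min_b\alpha_b$ and $v=\max(\alpha/2,\alpha-1/2)$.
\begin{itemize}
\item[(i)] There exists a stationary solution, and it is unique in law. It is ergodic and its energy has moments of all orders. We denote by $\mu_\star$ its law on $\mathcal C([0,\infty),\R^{2n})$.
\item[(ii)] For every $x\in\R^{2n}$ and $\eps>0$, there is $C$, locally uniform in $x$, such that
\[
\forall t\geqslant1,\qquad\|\Law(X^x_{t+\cdot})-\mu_\star\|_{TV}\leqslant C\,t^{-(v-\eps)} .
\]
\item[(iii)] Suppose that, for some $b\in\B$, $K_b(t)\geqslant ct^{-\alpha}$ for large $t$. If the initial position $q_b(0)$ differs from the stationary mean of $q_b$, then for large $t$,
\[
\|\Law(X^x_{t+\cdot})-\mu_\star\|_{TV}\geqslant
\begin{cases}c\,t^{-v}&\text{if }\alpha\neq1,\\ c\,(t\log t)^{-1/2}&\text{if }\alpha=1.\end{cases}
\]
\end{itemize}
\end{thm}

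\begin{rem}
$\rhd$ No smallness is required of the anharmonicity, the coupling or the temperature differences, and the $U_i$ may have several wells.

$\rhd$ The exponent is a signal-to-noise ratio. At times of order $t$, the initial position still produces a force of order $t^{-\alpha}$, while the noise averaged over such times is of order $t^{-(\alpha\wedge1)/2}$.

$\rhd$ $(\mathbf{H_2})$ always holds for asymptotically harmonic potentials, as in \cite{EPR1}, and also when $\nu\leqslant1$. For $\nu=2$ it reads $k<6$. We do not claim that it is optimal. For exponential kernels, \cite{RT} allows more potentials and gives an exponential rate. We do not treat pinning potentials which grow faster than the interaction, and we do not study the heat current.
\end{rem}

\subsection{Examples: power-law kernels and the fractional case}

The Fermi--Pasta--Ulam chain with fixed ends corresponds to $V_i(y)=U_1(y)=U_n(y)=y^2/2+y^4/4$, the other $U_i$ being zero. It satisfies $(\mathbf{H_1})$ with $k=4$, so $(\mathbf{H_2})$ holds for all $\nu\leqslant2$.

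The kernel $K(t)=(1+t)^{-\alpha}$ satisfies $(\mathbf{H_{poly}})$ with $\nu=2$, for every $\alpha>0$. This is seen on the formula
\[
\hat K(\omega)=\frac2{\Gamma(\alpha)}\int_0^\infty\frac{\lambda^{\alpha}e^{-\lambda}}{\lambda^2+\omega^2}\,d\lambda .
\]
The kernels with $\hat K(\omega)=(1+\omega^2)^{-\nu/2}$ satisfy $(\mathbf{H_{poly}})$ for every $\alpha\geqslant1$, and the convergence is then faster than any power.

Finally, let $K_b(t)=\kappa_bt^{2H-2}$, with $\kappa_b>0$, $H\in(1/2,1)$ and constant temperatures. Then $\hat K_b$ is a multiple of $|\omega|^{1-2H}$ and $Z_b$ is a multiple of a fractional Brownian motion. Here $\alpha=2-2H$ and $\nu=2H-1<1$.

\begin{cor}
In the fractional case, every chain satisfying $(\mathbf{H_1})$ has a unique stationary solution. For all $x$ outside a hyperplane, all $\eps>0$ and all large $t$,
\[
c\,t^{-(1-H)}\leqslant\|\Law(X^x_{t+\cdot})-\mu_\star\|_{TV}\leqslant C\,t^{-(1-H)+\eps}.
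\]
\end{cor}

Section \ref{sec:energy} contains the energy bound and the existence of a stationary solution. The coupling is described in Section \ref{sec:scheme}, and its Steps 1 and 2 are carried out in Section \ref{sec:steps}. Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}. Three auxiliary lemmas are proved in the appendices.

\section{Energy bounds and existence of a stationary solution}\label{sec:energy}

\subsection{Preliminaries}

From now on the three hypotheses hold. We fix $0<\eps<\min(1/2,\alpha/2,v/3)$ and set $m=\lceil\nu/2\rceil$.

To compare solutions with different pasts, we enlarge the class of initial conditions. A \emph{datum} at time $t_*$ is a pair $(x,f)$, where $f=(f_b)$ is continuous on $[0,\infty)$ and $\mathcal C^m$ on $[1,\infty)$, and whose \emph{size}
\[
|x|+\sup_{t\geqslant0}|f(t)|+\max_{b\in\B,\ l\leqslant m}\ \sup_{t\geqslant1}\ t^{\alpha_b+l-\eps}|f_b^{(l)}(t)|
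\]
is finite. The corresponding solution satisfies $X(t_*)=x$ and \eqref{eq:sys}, with
\[
F_b(t)=f_b(t-t_*)+\int_{t_*}^tK_b(t-s)p_b(s)\,ds .
\]
It exists and is unique up to explosion, by Picard iteration. \emph{Constants may depend on $\eps$ and on a bound for the size of the datum, but never on $t_*$.}

By $(\mathbf{H_1})$, $R^{-k}U(R\,\cdot)$ converges in $\mathcal C^1_{loc}$, as $R\to\infty$, to
\[
U_\infty(q)=\frac1k\sum_i\lambda_i|q_i|^k+\frac1k\sum_i\mu_i|q_{i+1}-q_i|^k,
\]
which is positive for $q\ne0$. Adding a constant, we assume that $U\geqslant1$. Then
\[
|q|\leqslant C\En^{1/k},\qquad|p|\leqslant C\En^{1/2},\qquad|\nabla U(q)|\leqslant C\En^{1-1/k}.
\]
We introduce the exponents
\[
a=\frac12-\frac1k,\qquad\sigma=1-\nu a,\qquad\sigma'=\frac12+a(1-\gamma).
\]
At energy $M$, the period of the chain is of order $M^{-a}$. We will see that the dissipation is then at least of order $M^\sigma$, and the work of the noise at most of order $M^{\sigma'}$. By $(\mathbf{H_2})$, we can choose a non-integer $\gamma\in\big(\frac{1\vee\nu}2,\frac{1+\nu}2\big)$, close to the right endpoint, such that
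\begin{equation}\label{eq:exp}
\frac1k\leqslant\sigma'<\sigma,\qquad\frac2k\leqslant\sigma\leqslant1 .
\end{equation}
The paths of $Z$ are locally $\mathcal C^\gamma$. Since $\gamma>1/2$, the integrals $\int p_b\,dZ_b$ are Young integrals, and
\begin{equation}\label{eq:balance}
d\En=\sum_bp_b\,(dZ_b-F_b\,dt).
\end{equation}
For $j\in\Z$, we set
\[
[z]_j=\|z-z(j)\|_{\mathcal C^\gamma([j-1,j+4])},\qquad\cZ_j=1+\sum_b[Z_b]_j,\qquad\vartheta=\max\Big(2,\frac{\sigma}{\sigma-\sigma'}\Big).
\]
Let $I$ be an interval starting at $t_*$ on which the solution exists. We extend $p$ and $\tilde q:=q-q(t_*)$ by $0$ outside $I$. With the convention $\sup\emptyset=0$, we define
\[
M_j=\sup_{I\cap[j,j+1]}\En,\qquad N_j=\Big(\sum_{i\geqslant0}w_iM_{j-i}^{1/k}\Big)^k,\qquad w_i=(1+i)^{-1-\eps}.
\]
Thus $N_j\geqslant M_j$, and $N_j$ measures the energy together with its past.

\begin{lem}\label{lem:work}
For $t\in I\cap[j,j+1]$ and $R>0$,
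\begin{equation}\label{eq:fric}
\big|F_b(t)-f_b(t-t_*)-(\chi(\cdot/R)K_b)*p_b(t)\big|\leqslant c(R)\,N_j^{1/k},\qquad|F_b(t)|\leqslant CN_j^{1/2},
\end{equation}
where $c(R)<\infty$ tends to $0$ as $R\to\infty$. Moreover, for every interval $J\subset I\cap[j,j+1]$ and every function $\phi$ with $|\phi|+|\dot\phi|\leqslant1$,
\begin{equation}\label{eq:work}
\Big|\int_J\phi\,p_b\,dZ_b\Big|\leqslant C\big(\cZ_jN_j^{\sigma'}+\cZ_j^2\big).
\end{equation}
\end{lem}

\begin{proof}
The first expression in \eqref{eq:fric} is the convolution of $\tilde q_b$ with the derivative of $(1-\chi(\cdot/R))K_b$. For $R\geqslant2$, this derivative is bounded by $Cs^{-1-2\eps}\mathbf 1_{s\geqslant R/2}$. For $R<2$, the same holds with $C$ depending on $R$. This gives the first bound, and $R=1$ gives the second.

Let $\tau=N_j^{-a}$, and let $Z^\tau$ be the convolution of $Z_b$ with an even mollifier supported in $[-\tau,\tau]$. Either $\tau=1$ or $\gamma<2$, so on $J$,
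\[
|Z_b-Z^\tau|\leqslant C\cZ_j\tau^\gamma,\qquad|\dot Z^\tau|+|\ddot Z^\tau|\leqslant C\cZ_j\tau^{\gamma-2}.
\]
Since $p_b=\dot q_b$, an integration by parts gives $|\int_J\phi p_b\,dZ^\tau|\leqslant C\cZ_jN_j^{1/k}\tau^{\gamma-2}$. We also integrate $\int_J\phi p_b\,d(Z_b-Z^\tau)$ by parts. The drift of $p_b$ is bounded by $CN_j^{1-1/k}$, and Young's estimate gives $|\int_J\phi(Z_b-Z^\tau)\,dZ_b|\leqslant C\cZ_j^2$. This second integral is therefore at most $C\cZ_j\tau^\gamma N_j^{1-1/k}+C\cZ_j^2$. Finally,
\[
N_j^{1/k}\tau^{\gamma-2}=\tau^\gamma N_j^{1-1/k}=N_j^{\sigma'}.\qedhere
\]
\end{proof}

\subsection{Dissipation at high energy}

We measure the dissipation on $[j,j+1]$ by
\[
\mathsf d_j=\sum_b\sup\Big\{\Big|\int p_b\psi\,dt\Big|^2:\ \psi\in\mathcal C_c^\infty(j,j+1),\ \|\psi\|_{H^{\nu/2}(\R)}\leqslant1\Big\}.
\]

\begin{lem}\label{lem:diss}
For each $\Lambda\geqslant1$ there is an integer $L$ with the following property. If $[j,j+1]\subset I$, $N_j\leqslant\Lambda M_j$ and $M_j\geqslant L\cZ_j^\vartheta$, then $M_j^\sigma\leqslant L\sum_{i=0}^L\mathsf d_{j-i}$.
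\end{lem}

\begin{proof}
Let $\mathcal K$ be the compact set of solutions $(Q,P)$ of $\dot Q=P$, $\dot P=-\nabla U_\infty(Q)$ on $[0,1]$ with energy $1$. None of them has $P_1\equiv0$. Indeed, if $Q_1$ is constant, the equations show in turn that $Q_2,\dots,Q_n$ are constant. Then $\nabla U_\infty(Q)=0$, and the energy vanishes by Euler's identity.

Suppose that the statement fails for every $L$, and take a sequence of counterexamples with $L\to\infty$. Write $M=M_j$. Then $M\to\infty$ and $\cZ_j=o(M^{1/2})$.

\smallskip
\noindent\textbf{First case: $k>2$.} Using \eqref{eq:fric} with $R$ arbitrarily small, we get $F_b=o(M^{1/2})$ uniformly on $[j,j+1]$. Since $1/\vartheta+\sigma'\leqslant1$, the right-hand side of \eqref{eq:work} is $o(M)$. By \eqref{eq:balance}, $\En=(1+o(1))M$ on all of $[j,j+1]$.

Cut this interval into pieces of length $\tau=1/\lceil M^a\rceil$. Rescale each piece to $[0,1]$, and divide $q$ by $M^{1/k}$ and $p$ by $M^{1/2}$. The rescaled impulse of the baths tends to $0$ uniformly. By Arzel\`a--Ascoli, the distance from the rescaled paths to $\mathcal K$ tends to $0$, uniformly over the pieces. By compactness of $\mathcal K$, there is a finite subset of $\mathcal C_c^\infty(0,1)$ such that every rescaled path satisfies $\int P_1\psi\geqslant c$ for some $\psi$ in this set.

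Putting these test functions back on their pieces gives $\Psi\in\mathcal C_c^\infty(j,j+1)$ with $\int p_1\Psi\geqslant cM^{1/2}$. Moreover $\|\Psi\|_{H^s}\leqslant C_s\tau^{-s}$ for integers $s$, hence for $s=\nu/2$ by interpolation. Therefore $\mathsf d_j\geqslant cM\tau^\nu\geqslant cM^\sigma$, a contradiction.

\smallskip
\noindent\textbf{Second case: $k=2$.} Here $\sigma=1$. Set $(Q,P)=M^{-1/2}(q,p)(j+\cdot)$. Since $N_j\leqslant\Lambda M$, the functions $P$ are uniformly bounded on each $[-R,1]$. Since $\mathsf d_{j-i}/M\to0$ for each $i$, every $P_b$ with $b\in\B$ tends to $0$ weakly-$*$ in $L^\infty(-R,1)$. Using \eqref{eq:fric} with $R$ arbitrarily large, we get $M^{-1/2}F_b\to0$ in $L^1(j,j+1)$. So a subsequence of $(Q,P)$ converges uniformly on $[0,1]$ to an element of $\mathcal K$ with $P_1\equiv0$, a contradiction.
\end{proof}

\subsection{A pathwise bound}

Fix $\beta>1/2$ such that $2\beta\leqslant1+\eps$ and $2\beta(1-\sigma)\leqslant1$. For $t_0\in\R$ and $S\geqslant2$, set
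\[
\rho(u)=\sqrt{S^2+(u-t_0)^2},\qquad\varphi(u)=(S/\rho(u))^\beta .
\]
Then $|\dot\rho|\leqslant1$, $|\dot\varphi|\leqslant\varphi/\rho$ and $\sum_j\varphi(j)^2\leqslant CS$.

\begin{propo}\label{prop:path}
For every $A_0$ there are $C$ and $S_0$ such that the following holds for all $t_0$ and all $S\geqslant S_0$. If
\begin{equation}\label{eq:goodnoise}
\sum_{j\in\Z}\varphi(j)^2\cZ_j^\vartheta\leqslant A_0S,
\end{equation}
then the solution is global and, with $I=[t_*,\infty)$,
\[
\sum_{j\in\Z}\varphi(j)^2N_j^\sigma\leqslant CS .
\]
\end{propo}

\begin{proof}
Let $I=[t_*,t]$, with $t$ before the explosion time. Set
\[
Y=\sup_I\varphi^2\En,\qquad\Sigma=\sum_j\varphi(j)^2M_j^\sigma,\qquad D=\sum_b\iint_{I^2}K_b(|u-s|)(\varphi p_b)(u)(\varphi p_b)(s)\,du\,ds .
\]

\noindent\textbf{First step: the dissipation controls $\Sigma$.} We have $\sum_{i\geqslant0}w_i\varphi(j+i)^2\leqslant C\varphi(j)^2$. Indeed, $\varphi(j+i)\leqslant2\varphi(j)$ when $i\leqslant\rho(j)/2$, and the other terms add up to at most $CS\rho(j)^{-1-\eps}\leqslant C\varphi(j)^2$. Since $k\sigma\geqslant1$, Jensen's inequality gives
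\begin{equation}\label{eq:NM}
\sum_j\varphi(j)^2N_j^\sigma\leqslant C_0\Sigma .
\end{equation}
Next, Plancherel's formula and $(\mathbf{H_{poly}})$ give
\[
D\geqslant c\sum_b\|\varphi p_b\|_{H^{-\nu/2}}^2\geqslant c\sum_j\varphi(j)^2\mathsf d_j .
\]
The last inequality follows by duality from
\[
\Big\|\sum_j\theta_j\psi_j\Big\|_{H^s}^2\leqslant C\sum_j\|\psi_j\|^2_{H^s},
\]
where $\theta_j$ equals $\varphi(j)/\varphi$ on $[j,j+1]$, is supported in $[j-1,j+2]$ and has uniformly bounded derivatives. This bound is clear for integers $s\geqslant0$ and extends by interpolation.

Choose $\Lambda$ with $C_0\Lambda^{-\sigma}\leqslant1/2$, and let $L$ be given by Lemma \ref{lem:diss}. The indices with $N_j>\Lambda M_j$ contribute at most $\Sigma/2$ to $\Sigma$. Those with $M_j<L\cZ_j^\vartheta$ contribute at most $LA_0S$. At most two intervals $[j,j+1]$ meet $I$ without being contained in it, and they contribute at most $CY$. Lemma \ref{lem:diss} applies to all other non-zero terms. Hence
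\begin{equation}\label{eq:Sigma}
\Sigma\leqslant C(D+Y+S).
\end{equation}

\noindent\textbf{Second step: the weight almost commutes with the friction.} By \eqref{eq:balance},
\begin{equation}\label{eq:weighted}
(\varphi^2\En)(t)+\frac D2=(\varphi^2\En)(t_*)+\int_I2\varphi\dot\varphi\,\En\,du+\sum_b\int_I\varphi^2p_b\big(dZ_b-f_b(u-t_*)du\big)-\sum_b\mathcal R_b,
\end{equation}
where
\[
\mathcal R_b=\iint_{t_*<s<u<t}\varphi(u)\big(\varphi(u)-\varphi(s)\big)K_b(u-s)\,p_b(u)p_b(s)\,ds\,du .
\]
The integral of $2\varphi\dot\varphi\En$ and the contribution of $K_b^\flat$ to $\mathcal R_b$ are both bounded by
\[
C\sum_j\frac{\varphi(j)^2M_j}{\rho(j)}\leqslant C\,\frac{Y^{1-\sigma}}S\,\Sigma .
\]
Here we used $M_j\leqslant CY\varphi(j)^{-2}$ and $2\beta(1-\sigma)\leqslant1$.

Set $\Gamma(u,s)=\varphi(u)(\varphi(u)-\varphi(s))K_b^\sharp(u-s)$, extended by $0$ for $s\geqslant u$. After two integrations by parts, the contribution of $K_b^\sharp$ to $\mathcal R_b$ is
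\begin{equation}\label{eq:ipp}
\iint_{I^2}\partial_u\partial_s\Gamma\ \tilde q_b(u)\tilde q_b(s)\,ds\,du-\tilde q_b(t)\int_I\partial_s\Gamma(t,s)\,\tilde q_b(s)\,ds .
\end{equation}
Let $\Delta=u-s\geqslant1/2$ and $\Gamma_1=S^{-\eps}\varphi(u)^2\Delta^{-1-\eps}$. We claim that
\[
|\partial_s\Gamma|\leqslant C\Gamma_1+C\frac{\varphi(u)\varphi(s)}{\rho(s)},\qquad
|\partial_u\partial_s\Gamma|\leqslant C\Gamma_1+C\frac{\varphi(u)\varphi(s)}{\rho(u)\rho(s)} .
\]
Recall that the $l$-th derivative of $K_b^\sharp$ is $O(\Delta^{-2\eps-l})$. If $\Delta\leqslant\rho(u)/2$, then $|\varphi(u)-\varphi(s)|\leqslant C\varphi(u)\Delta/\rho(u)$, and both derivatives are at most $C\varphi(u)^2\rho(u)^{-1}\Delta^{-2\eps}\leqslant C\Gamma_1$. If $\Delta>\rho(u)/2$, then also $\Delta>\rho(s)/3$. In this case the derivatives of $\varphi(u)^2K_b^\sharp(\Delta)$ are at most $C\Gamma_1$, and those of $\varphi(u)\varphi(s)K_b^\sharp(\Delta)$ are bounded by the second terms. This proves the claim.

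In \eqref{eq:ipp}, the terms with $\Gamma_1$ are at most $CS^{-\eps}\sum_j\varphi(j)^2N_j^{2/k}$. By Cauchy--Schwarz and $\int\rho^{-2}=\pi/S$, the others are at most $CS^{-1/2}\sum_j\varphi(j)^2M_j^{2/k}$. By \eqref{eq:exp} and \eqref{eq:NM}, the expression \eqref{eq:ipp} is thus bounded by $CS^{-\eps}\Sigma$.

\smallskip
\noindent\textbf{Third step: conclusion.} The term with $f_b$ in \eqref{eq:weighted} contributes at most $CY^{1/2}$ on $[t_*,t_*+1]$. After that time, an integration by parts bounds it by $C\sum_j\varphi(j)^2M_j^{1/k}$. For every $\delta>0$, the choice of $\vartheta$ gives
\[
M_j^{1/k}+\cZ_jN_j^{\sigma'}+\cZ_j^2\leqslant\delta N_j^\sigma+C_\delta\cZ_j^\vartheta .
\]
By \eqref{eq:work}, \eqref{eq:goodnoise} and \eqref{eq:NM}, the left-hand side of \eqref{eq:weighted} is therefore at most
\[
C\big(\delta+S^{-\eps}+Y^{1-\sigma}/S\big)\Sigma+CY^{1/2}+C_\delta S .
\]
This expression is non-decreasing in $t$, so it also bounds $Y$. Combine this with \eqref{eq:Sigma} and fix $\delta$ small. We obtain constants $c_1,C_1$ such that, for large $S$,
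\[
Y^{1-\sigma}\leqslant c_1S\quad\Longrightarrow\quad Y+\Sigma\leqslant C_1S .
\]
For large $S$, we have $(2C_1S)^{1-\sigma}\leqslant c_1S$, and $Y\leqslant C_1S$ when $t=t_*$. Since $Y$ is continuous in $t$, it never reaches $2C_1S$. So the solution is global and $\Sigma\leqslant C_1S$ for all $t$. We conclude by \eqref{eq:NM}.
\end{proof}

The next lemma, proved in Appendix \ref{app:noise}, shows that \eqref{eq:goodnoise} is very likely.

\begin{lem}\label{lem:noise}
Let $\nu>0$, $0<\gamma<(1+\nu)/2$ and $\vartheta\geqslant2$ be arbitrary. Let $z$ be a centered Gaussian process with stationary increments. Suppose that the spectral density of $\dot z$ is at most $C|\omega|^{\eps-1}$ for $|\omega|\leqslant1$ and $C|\omega|^{-\nu}$ for $|\omega|\geqslant1$. Then there are $A_0,c>0$ such that, for all $t_0$ and $S\geqslant2$,
\[
\PP\Big(\sum_j\varphi(j)^2[z]_j^\vartheta>A_0S\Big)\leqslant e^{-cS^c}.
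\]
\end{lem}

It applies to each $Z_b$. To see that $\hat K_b(\omega)\leqslant C|\omega|^{\eps-1}$ near $0$, split the integral at $1/|\omega|$ and integrate the tail by parts. Consequently, solutions are almost surely global, and from now on $I=[t_*,\infty)$. Taking $t_0=j$ in Proposition \ref{prop:path}, we get, for data of bounded size,
\begin{equation}\label{eq:moments}
\forall l\geqslant1,\qquad\sup_{j,\,t_*}\E[N_j^l]<\infty .
\end{equation}

\subsection{Existence}

Let $X^{(s)}$ be the solution with datum $(0,0)$ at time $-s$, extended by $0$ before $-s$. Let $\pi_L$ be the law of $(X^{(s)},Z)$ when $s$ is uniform on $[1,L]$ and independent of $Z$.

\begin{propo}\label{prop:exist}
The family $(\pi_L)_{L\geqslant2}$ is tight for locally uniform convergence. Every limit point as $L\to\infty$ is a stationary solution, and its energy has moments of all orders.
\end{propo}

\begin{proof}
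Tightness and the moment bounds follow from \eqref{eq:moments}, \eqref{eq:fric} and the equation. A fixed time shift changes $\pi_L$ by $O(1/L)$ in total variation, so the limit is stationary. The friction of $X^{(s)}$ is given by \eqref{eq:Fstat}. Since $\dot K_b^\sharp$ is integrable, the tail of this convolution is uniformly small in $L^1(\PP)$, and the equation passes to the limit.

Finally, let $\mathcal F_t$ be generated by the increments of $Z$ before $t$. The process is non-anticipating if and only if
\[
\E\big[\Psi\,\big(\Phi(Z)-\E[\Phi(Z)|\mathcal F_t]\big)\big]=0
\]
for every $t$, every bounded continuous function $\Psi$ of $(X(u))_{u\leqslant t}$ and every bounded measurable $\Phi$. The law of $Z$ does not depend on $L$, and measurable functions of $Z$ are $L^1$-limits of continuous ones. So this identity passes to the limit.
\end{proof}

\section{General coupling procedure}\label{sec:scheme}

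A random datum at time $t_*$ is called non-anticipating if it is a measurable function of the increments of the noise before $t_*$ and of an independent random variable. Our aim is the following result.

\begin{propo}\label{prop:coupling}
Let $X$ and $\bar X$ be solutions started at deterministic times $t_*,\bar t_*\leqslant-1$ from non-anticipating data, of sizes $\mathsf s$ and $\bar{\mathsf s}$. For every $A$ there is $C_A$, independent of the data and of the starting times, such that for $t\geqslant1$,
\[
\|\Law(X_{t+\cdot})-\Law(\bar X_{t+\cdot})\|_{TV}\leqslant C_A\,t^{-(v-3\eps)}+\PP(\mathsf s>A)+\PP(\bar{\mathsf s}>A).
\]
\end{propo}

A bar always refers to the second solution.

\subsection{Decomposition of the noise}

For $b\in\B$ and each \emph{level} $\ell\in\{0,4,5,6,\dots\}$, let $W_{b,\ell}$ be independent two-sided Wiener processes. Let $\eta_{b,\ell}$ be the stationary solution of
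\[
(1+2^\ell\partial_t)^m\eta_{b,\ell}=c_{b,\ell}\,\dot W_{b,\ell},\qquad c_{b,\ell}^2=c_*\,2^{\ell((1-\alpha_b)_+-\eps)} .
\]
Its spectral density is $c_{b,\ell}^2(1+4^\ell\omega^2)^{-m}$. This is at most $c_*2^{-\ell\eps}|\omega|^{-(1-\alpha_b)_+}$ for $|\omega|\leqslant1$, and at most $c_*2^{-\ell\eps}|\omega|^{-\nu}$ for $|\omega|\geqslant1$. For $c_*$ small, the sum over $\ell$ is therefore at most $T_b\hat K_b$. We may thus write
\[
Z_b(t)=Z_b^{\rm res}(t)+\sum_\ell\int_0^t\eta_{b,\ell}(s)\,ds,
\]
where $Z_b^{\rm res}$ is an independent Gaussian process with stationary increments. The property that we need is the following: for $h$ smooth and compactly supported,
\begin{equation}\label{eq:shift}
\text{adding }\ c_{b,\ell}^{-1}(1+2^\ell\partial_t)^mh\ \text{ to }\dot W_{b,\ell}\ \text{ adds exactly }h\text{ to }\eta_{b,\ell}.
\end{equation}
We set $Z_b^\circ=Z_b-\int_0^\cdot\eta_{b,0}$ and $y_j=(\eta_{b,0}^{(l)}(j))_{b\in\B,\,l<m}$.

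\subsection{Admissibility}

An integer $j\geqslant0$ is called \emph{admissible} if
\[
N_{j-1}+\bar N_{j-1}+|y_j|+|\bar y_j|+\sum_b[Z_b^\circ]_j\leqslant R_0 .
\]

\begin{lem}\label{lem:adm}
Given $A$, one can choose $R_0$ so that the following holds for any coupling of the two solutions, any $t_0\geqslant0$ and all large $S$. The probability that $\mathsf s\vee\bar{\mathsf s}\leqslant A$ and that $[t_0,t_0+S]$ contains no admissible time is at most $Ce^{-cS^c}$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:noise} to $Z_b$, $\bar Z_b$ and $Z_b^\circ$. Apply it also to the primitives of $\eta_{b,0}$ and $\bar\eta_{b,0}$, with $(\nu,\gamma)$ replaced by $(2m,m+1/4)$. Each application involves only one marginal of the coupling. Outside the exceptional events, these bounds and Proposition \ref{prop:path} show that the average of
\[
N_{j-1}^\sigma+\bar N_{j-1}^\sigma+|y_j|+|\bar y_j|+\sum_b[Z_b^\circ]_j
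\]
over $j\in[t_0,t_0+S]$ is at most a constant depending only on $A$. One of the terms is at most the average.
\end{proof}

\subsection{Scheme of coupling}

The two solutions share $Z^{\rm res}$ and all Wiener increments before time $0$. The other increments are generated progressively. Each operation chooses a level and an unused interval with integer endpoints, and samples the increments of $W$ and $\bar W$ on it from a coupling of two Wiener measures. The choices depend only on what has already been generated. Thus each of $W$ and $\bar W$ is a family of independent Wiener processes, independent of $Z^{\rm res}$, and both solutions have the correct law.

Increments are taken equal unless stated otherwise. Between trials, at time $j$, level $0$ has been generated up to $j$ and the other levels up to $j+4$. This determines whether $j$ is admissible. If $\mathsf s\vee\bar{\mathsf s}\leqslant A$, the first trial begins at the first admissible time. A trial beginning at $j$ has three steps.
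\begin{itemize}
\item[$\ast$] \textbf{Step 1}: Use level $0$ on $[j,j+16]$ to obtain $\bar X(j+3)=X(j+3)$.
\item[$\ast$] \textbf{Step 2}: For $\ell=4,5,\dots$, use level $\ell$ on $[j+2^{\ell-1},j+2^{\ell+1}]$ to cancel the difference of the frictions. Stop at the first failure.
\item[$\ast$] \textbf{Step 3}: A trial which fails in Step 1 ends at $j+16$, and one which fails at level $\ell$ ends at $j+2^{\ell+1}$. The next trial begins at the first admissible time after the end.
\end{itemize}
We will see that, after a failed trial has ended, $\bar\eta_{b,\ell}=\eta_{b,\ell}$ for all $\ell\geqslant4$ until the next Step 2. In particular, $\bar Z^\circ$ and $Z^\circ$ have the same increments on $[j,j+8]$ whenever a trial begins at $j$.

\section{Lower bound for the successful-coupling probability}\label{sec:steps}

In this section, a trial begins at an admissible time, which we take as the origin. Probabilities are conditional on what has been generated so far. Constants depend on $A$ and $R_0$, but not on this conditioning. Set
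\[
\chi_0(t)=\chi(t/16),\qquad\chi_\ell(t)=\chi(t/2^{\ell+1})-\chi(t/2^\ell)\quad(\ell\geqslant4).
\]
These functions add up to $1$, and $\chi_\ell$ is supported in $[2^{\ell-1},2^{\ell+1}]$ for $\ell\geqslant4$. For $t\geqslant0$, define
\begin{equation}\label{eq:G}
G_b(t)=\bar f_b(t-\bar t_*)-f_b(t-t_*)+\int_{-\infty}^{t\wedge3}K_b(t-s)(\bar p_b-p_b)(s)\,ds .
\end{equation}
Then $G_b=\bar F_b-F_b$ on $[0,3]$, and also on $[3,\infty)$ if the two paths agree there.

\subsection{Step 1 (hitting step)}

We use two deterministic lemmas, which are proved in Appendix \ref{app:control}.

\begin{lem}\label{lem:approx}
Let $s_0<2$ and $\delta>0$. Let $\mathcal K$ be a compact set of triples $(x,x',\Phi)$, with $x,x'\in\R^{2n}$ and $\Phi\in\mathcal C([s_0,2],\R^\B)$. There are $C$ and a finite set $\mathcal U\subset\mathcal C_c^\infty((s_0,2),\R^\B)$ with the following property. For each triple in $\mathcal K$, there is $u\in\mathcal U$ such that the solution of
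\begin{equation}\label{eq:free}
dq=p\,dt,\qquad dp=-\nabla U(q)\,dt+\sum_be_b(d\Phi_b+u_b\,dt),
\end{equation}
started from $x$ at time $s_0$, is bounded by $C$ on $[s_0,2]$ and ends within distance $\delta$ of $x'$.
\end{lem}

\begin{lem}\label{lem:feedback}
Let $r\geqslant1$ and $\Lambda\geqslant1$. There are $C$ and a smooth map $\kappa:[2,3)\to\R^r$ with the following property. Suppose that $z=(z_1,\dots,z_r)$ satisfies, on $[2,t]\subset[2,3)$,
\[
\dot z_i=a_iz_{i+1}+\sum_{l\leqslant i}b_{il}z_l\quad(1\leqslant i\leqslant r),\qquad z_{r+1}:=\kappa\cdot z,
\]
where the coefficients are functions of time with $\Lambda^{-1}\leqslant a_i\leqslant\Lambda$ and $|b_{il}|\leqslant\Lambda$. Then
\[
|z(t)|\leqslant C(3-t)|z(2)|,\qquad|z_{r+1}(t)|\leqslant C|z(2)| .
\]
\end{lem}

\begin{lem}\label{lem:step1}
There are $C,\delta_1>0$ and a coupling of the level $0$ increments on $[0,16]$ such that, with probability at least $\delta_1$,
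\begin{itemize}
\item[(a)] $X$ and $\bar X$ are bounded by $C$ on $[0,3]$, and $\bar X(3)=X(3)$;
\item[(b)] $\bar\eta_{b,0}-\eta_{b,0}=\chi_0G_b$ on $[3,\infty)$ for every $b$, as long as the level $0$ increments are equal after time $16$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{First step: bounds on the first solution.} By admissibility, there is an event $E_1$ of probability at least $1/2$ on which the $\mathcal C^\gamma$ norm of $Z-Z(0)$ on $[0,4]$ is bounded by a constant. On $E_1$, $M:=\sup_{[0,4]}\En$ is bounded too. Indeed, integrate \eqref{eq:balance} from $0$. The friction generated after time $0$ does non-positive work, since $\hat K_b\geqslant0$. The rest of $F_b$ is bounded, since $N_{-1}\leqslant R_0$. The work of the noise is estimated by \eqref{eq:work}, applied to a $\mathcal C^\gamma$ extension of $Z|_{[0,4]}$. This gives $M\leqslant C(1+M^{1/2}+M^{\sigma'})$, hence $M\leqslant C$.

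It follows that, on $E_1$, the impulse $\Phi_b=Z_b-Z_b(0)-\int_0^\cdot F_b$ lies in a fixed compact subset of $\mathcal C([0,3])$.

\smallskip
\noindent\textbf{Second step: a candidate for the second solution.} Let $\zeta_b$ be the Taylor polynomial of degree $m-1$ of $\bar\eta_{b,0}-\eta_{b,0}$ at $0$. Its coefficients are bounded. Let $\theta=\chi(\cdot/s_0)$, with $s_0\in(0,1)$. For a control $u$ which vanishes outside $[s_0,3]$, we try to achieve
\begin{equation}\label{eq:h}
\bar\eta_{b,0}-\eta_{b,0}=h_b:=\theta\zeta_b+(1-\theta)\chi_0G_b+u_b .
\end{equation}
Under \eqref{eq:h}, the second equation reads, on $[0,3]$,
\begin{equation}\label{eq:diff}
\frac d{dt}(\bar q-q)=\bar p-p,\qquad\frac d{dt}(\bar p-p)=\nabla U(q)-\nabla U(\bar q)+\sum_be_b\big(\theta(\zeta_b-G_b)+u_b\big).
\end{equation}
For the moment, we \emph{define} $\bar X$ by \eqref{eq:G} and \eqref{eq:diff}, and we choose $u$.

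We take $s_0$ so small that, on $E_1$, $\bar X-X$ moves by at most $1$ during $[0,s_0]$. After $s_0$, the memory is absent from \eqref{eq:diff}, and $\bar X$ solves \eqref{eq:free}.

On $[2,3]$, we take $u_b=0$ for $b\neq1$ and consider the vector
\[
z=\big(\bar q_n-q_n,\ \bar p_n-p_n,\ \dots,\ \bar q_1-q_1,\ \bar p_1-p_1,\ u_1,\ \dots,\ u_1^{(m-1)}\big).
\]
It satisfies a system of the form in Lemma \ref{lem:feedback}, with $r=2n+m$ and $z_{r+1}=u_1^{(m)}$. Each $a_i$ is either $1$ or an average of some $V_l''$. On $E_1$, and as long as $|z|\leqslant1$, the coefficients satisfy the required bounds with a fixed $\Lambda$. We define $u_1$ by the feedback of the lemma, starting at time $2$ with vanishing derivatives of order less than $m$. There is then $\delta>0$ such that, on $E_1\cap\{|\bar X(2)-X(2)|\leqslant\delta\}$, we have $|z|<1$ on $[2,3)$, $z(3)=0$, and $u_1^{(m)}$ is bounded.

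On $[s_0,2]$, we use Lemma \ref{lem:approx} with this $\delta$ and the triples $(\bar X(s_0),X(2),\Phi)$. Since $\mathcal U$ is finite, one fixed $u\in\mathcal U$ works on an event $E\subset E_1$ of probability at least $1/(2\#\mathcal U)$. We choose this $u$.

The resulting control is adapted to the level $0$ Wiener processes. On $E$, property (a) holds, $u$ is $\mathcal C^{m-1}$, and $u^{(m)}$ is bounded.

\smallskip
\noindent\textbf{Third step: regularity of $h$.} We work on $E$ and put $\bar X=X$ after time $3$. Say that a function is \emph{$l$-regular} if its $\mathcal C^l$ norm on each compact subset of $(0,4]$ is bounded by a constant. If $p_b$ is $l$-regular with $l\leqslant m$, then so is $F_b$. To see this, split $p_b$ with a smooth cut-off. For the recent part, we differentiate $p_b$ and use $K_b\in L^1_{loc}$. For the older part, we differentiate $K_b$ and use $N_{-1}\leqslant R_0$, as in Lemma \ref{lem:work}. In the same way, $G_b$ is $l$-regular if $\bar p_b-p_b$ is.

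Since $\gamma>m-1$, an induction in \eqref{eq:sys} shows that $X$ is $(m-1)$-regular. An induction in \eqref{eq:diff} then shows that $\bar X-X$ is $m$-regular, and hence so is $G_b$. On $[4,16]$, the derivatives of $G_b$ are bounded by differentiating the kernel. Therefore
\[
g_b:=c_{b,0}^{-1}(1+\partial_t)^mh_b
\]
is bounded by a constant on $E$, and it vanishes after time $16$. The process $g$ is adapted. We set it equal to $0$ from the first time at which it exceeds this constant or ceases to be defined, which changes nothing on $E$.

\smallskip
\noindent\textbf{Fourth step: the coupling.} Write $W=(W_{b,0})_b$ and $\Theta=\exp(-\int g\,dW-\frac12\int|g|^2)$. By Girsanov's theorem, $W+\int g$ is a Wiener process under $\Theta\PP$. Consider the image of the measure $(\Theta\wedge1)\mathbf 1_E\PP$ under $W\mapsto(W,W+\int g)$. Both of its marginals are dominated by the Wiener measure, so it can be completed into a coupling. By Cauchy--Schwarz, its mass is at least
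\[
\frac{\PP(E)^2}{\E[1\vee\Theta^{-1}]}\geqslant\delta_1>0 .
\]
On this part of the coupling, the two sides of \eqref{eq:h} solve the same differential equation of order $m$, with the same initial values. So \eqref{eq:h} holds, the second solution equals the candidate on $[0,3]$, and (a) and (b) follow.
\end{proof}

\subsection{Step 2 (sticking step)}

Suppose that Step 1 has succeeded. The functions $G_b$ are then known. For $t\geqslant4$,
\[
\int_{-\infty}^3K_b(t-s)p_b(s)\,ds=K_b(t-3)\tilde q_b(3)+\int_{-\infty}^3\dot K_b(t-s)\tilde q_b(s)\,ds,
\]
and similarly for $\bar p_b$. We have $(t+i)^{-1-\alpha_b-l}\leqslant t^{-\alpha_b-l+\eps}w_i$ for $i\geqslant0$. Hence admissibility, property (a) and the bound on the data give
\begin{equation}\label{eq:Gdecay}
|G_b^{(l)}(t)|\leqslant C\,t^{-\alpha_b-l+\eps}\qquad(t\geqslant4,\ l\leqslant m).
\end{equation}
For $\ell\geqslant4$, set $g_{b,\ell}=c_{b,\ell}^{-1}(1+2^\ell\partial_t)^m(\chi_\ell G_b)$ and $g_\ell=(g_{b,\ell})_b$. Since
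\[
\alpha_b-\tfrac12+\tfrac12(1-\alpha_b)_+=\max\big(\alpha_b/2,\ \alpha_b-1/2\big)\geqslant v,
\]
we deduce from \eqref{eq:Gdecay} that
\begin{equation}\label{eq:cost}
\|g_\ell\|_{L^2}\leqslant C\sum_bc_{b,\ell}^{-1}\,2^{\ell(1/2-\alpha_b+\eps)}\leqslant C\,2^{-\ell(v-2\eps)} .
\end{equation}

We couple the level $\ell$ increments on $[2^{\ell-1},2^{\ell+1}]$ along the direction $g_\ell$, as in \cite{H,V}. The components of the two white noises orthogonal to $g_\ell$ are equal. Their components $\xi,\bar\xi$ along $g_\ell/\|g_\ell\|_{L^2}$ are standard normal variables, coupled so as to maximize $\PP(\bar\xi=\xi+\|g_\ell\|_{L^2})$. Level $\ell$ succeeds if this equality holds, or if $g_\ell=0$. The probability of failure is the total variation distance between $\mathcal N(0,1)$ and $\mathcal N(\|g_\ell\|_{L^2},1)$. By \eqref{eq:cost}, it is at most
\begin{equation}\label{eq:fail}
\min\big(1-c,\ C\,2^{-\ell(v-2\eps)}\big).
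\end{equation}

Whatever the outcome, the two white noises differ by a multiple of $g_\ell$. By \eqref{eq:shift}, $\bar\eta_{b,\ell}-\eta_{b,\ell}$ is a multiple of $\chi_\ell G_b$, and so it vanishes after time $2^{\ell+1}$. This is the property announced in Section \ref{sec:scheme}.

If all levels succeed, then $d\bar Z_b-dZ_b=G_b\,dt$ on $[3,\infty)$. The path equal to $\bar X$ before time $3$ and to $X$ afterwards then solves the second equation. By uniqueness, $\bar X=X$ on $[3,\infty)$. The bounds \eqref{eq:fail} are summable and bounded away from $1$, so we have proved the following.

\begin{propo}\label{prop:trial}
There are $\delta_0,C>0$ such that every trial has the following properties, conditionally on its past. With probability at least $\delta_0$ it succeeds, and the two solutions then coincide forever, starting three time units after its beginning. For $s\geqslant1$, the probability that it fails and lasts longer than $s$ is at most $Cs^{-(v-2\eps)}$.
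\end{propo}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Proof of Proposition \ref{prop:coupling}}

We may assume that $t$ is large. Let $J$ be the smallest integer with $(1-\delta_0)^J\leqslant t^{-v}$, so that $J=O(\log t)$. We discard the event $\{\mathsf s\vee\bar{\mathsf s}>A\}$ and the following three events.
\begin{itemize}
\item Some interval $[i,i+\sqrt t]$, with $i\in\{0,\dots,\lceil t\rceil\}$, contains no admissible time. By Lemma \ref{lem:adm}, its probability decays faster than any power of $t$.
\item The first $J$ trials fail. Its probability is at most $t^{-v}$.
\item One of the first $J$ trials fails and lasts longer than $t/(2J)$. By Proposition \ref{prop:trial}, its probability is at most $CJ(t/J)^{-(v-2\eps)}\leqslant Ct^{-(v-3\eps)}$.
\end{itemize}
Outside these events, a successful trial begins before time $J\sqrt t+t/2\leqslant t-3$. Thus $\bar X_{t+\cdot}=X_{t+\cdot}$, and the coupling inequality concludes.\qed

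\subsection{Proof of (i) and (ii)}

Take the stationary solution of Proposition \ref{prop:exist}, and let $\mu_\star$ be its law. Apply Proposition \ref{prop:coupling} to $X^{(s)}$ and to the solution with datum $(x,0)$ at time $-1$. This gives
\[
\|\Law(X^x_{t+1+\cdot})-\Law(X^{(s)}_{t+\cdot})\|_{TV}\leqslant C\,t^{-(v-3\eps)},
\]
uniformly in $s\geqslant1$ and locally uniformly in $x$. The total variation distance is convex and lower semicontinuous under weak convergence. Averaging over $s$ and passing to the limit gives (ii), since $\eps$ is arbitrarily small.

Now let $X$ be any stationary solution. After time $t_*=-1$, it is the solution with datum $(X(t_*),f)$, where
\[
f_b(t)=\int_0^\infty K_b^\flat(t+s)p_b(t_*-s)\,ds+K_b^\sharp(t)q_b(t_*)+\int_0^\infty\dot K_b^\sharp(t+s)q_b(t_*-s)\,ds .
\]
Since $\E|q(0)|<\infty$, the integral $\int_0^\infty(1+s)^{-1-\eps}|q(t_*-s)|\,ds$ is almost surely finite. So the datum has finite size almost surely. By Definition \ref{def:stat}, it can be realized as a non-anticipating datum. Compare $X$ with $X^{(1)}$ by Proposition \ref{prop:coupling}, and let $t\to\infty$ and then $A\to\infty$. We get $\Law(X_{0+\cdot})=\mu_\star$, which proves uniqueness.

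Finally, let $E$ be a shift-invariant event for $X$ with $\PP(E)>0$. For every $t$, it coincides almost surely with an event depending only on $(X(s))_{s\leqslant t}$. The increments of $Z$ are ergodic, because they are Gaussian and have a spectral density. Hence $\PP(E|Z)=\PP(E)$. Conditioning on $E$ therefore preserves the law of $Z$ and all the requirements of Definition \ref{def:stat}. By uniqueness, it preserves the law of $X$, so $\PP(E)=1$.\qed

\subsection{Proof of (iii)}

Write $K=K_b$, and note that the assumption forces $\alpha_b=\alpha$. Let $\mathsf y(t)$ be the difference between $q_b(t)$ and the stationary mean of $q_b$. Take $\psi\in\mathcal C_c^\infty(2,3)$ non-negative with integral $1$, and set $\psi_t(s)=t^{-1}\psi(s/t)$. The statistic
\[
\mathcal S_t=\int\psi_t(s)\Big\{dp_b(s)+\Big[\partial_bU(q(s))+\int_t^sK(s-u)p_b(u)\,du+K(s-t)\mathsf y(t)\Big]ds\Big\}
\]
is a function of $X_{t+\cdot}$. Using \eqref{eq:sys} and integrating by parts the friction generated before $t$, we find
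\[
\mathcal S_t=\xi_t+\Delta_t-R_t(0)\quad\text{for }X^x,\qquad\mathcal S_t=\xi_t-R_t(-\infty)\quad\text{for the stationary solution},
\]
where
\[
\xi_t=\int\psi_t\,dZ_b,\qquad\Delta_t=\mathsf y(0)\int\psi_tK,\qquad R_t(u_0)=\int\psi_t(s)\int_{u_0}^t\dot K(s-u)\mathsf y(u)\,du\,ds .
\]
The number $\Delta_t$ is deterministic, and $|\Delta_t|\asymp t^{-\alpha}$.

We claim that $\E|R_t|=o(t^{-\alpha})$ in both cases. Let $\delta>0$. By ergodicity, there is $L$ such that $\E|L^{-1}\int_u^{u+L}\mathsf y|\leqslant\delta$ for the stationary solution. By (ii) and \eqref{eq:moments}, the same holds for $X^x$, with $2\delta$, when $u$ is large. Cut the range of $u$ into intervals of length $L$, and replace $\dot K(s-u)$ by a constant on each of them. Since $s-u\geqslant t$, the bounds on $\dot K$ and $\ddot K$ give
\[
\E|R_t|\leqslant C\delta\,t^{-\alpha}+C_\delta\,t^{-\alpha-1},
\]
which proves the claim.

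Set $\varsigma_t^2=t^{-1}\int_0^t|K|$. The variable $\xi_t$ is centered Gaussian, with variance at most
\[
C\iint|K(|s-u|)|\,\psi_t(s)\psi_t(u)\,ds\,du\leqslant C\varsigma_t^2 .
\]
The expectations of $\sin(\mathcal S_t/\varsigma_t)$ under the two laws differ by
\[
e^{-\mathrm{Var}(\xi_t)/(2\varsigma_t^2)}\sin(\Delta_t/\varsigma_t)+o(t^{-\alpha}/\varsigma_t).
\]
Finally, $t^{-\alpha}/\varsigma_t$ is of order $t^{-v}$ if $\alpha\neq1$, and of order $(t\log t)^{-1/2}$ if $\alpha=1$. In particular it tends to $0$, so the total variation distance is at least $c\,t^{-\alpha}/\varsigma_t$ for large $t$.\qed

\appendix

\section{Proof of Lemma \ref{lem:noise}}\label{app:noise}

Consider the seminorm $\mathcal N(z)=(S^{-1}\sum_j\varphi(j)^2[z]_j^\vartheta)^{1/\vartheta}$. By Kolmogorov's criterion and stationarity, $\E\,\mathcal N(z)\leqslant C$. The Gaussian concentration inequality (see \cite{Bog}) states that
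\[
\PP\big(\mathcal N(z)>\E\,\mathcal N(z)+1\big)\leqslant e^{-1/(2\varsigma^2)},
\]
where $\varsigma$ is the supremum of $\mathcal N$ on the unit ball of the Cameron--Martin space. It is thus enough to prove that $\varsigma\leqslant CS^{-c}$.

Let $\mathsf f$ be the spectral density. An element $h$ of the unit ball has $\dot h(t)=c\int e^{i\omega t}g(\omega)\sqrt{\mathsf f(\omega)}\,d\omega$, with $\|g\|_{L^2}\leqslant1$. Split $h=h^{\rm lo}+h^{\rm hi}$ according to whether $|\omega|\leqslant\delta$ or $|\omega|>\delta$, where $\delta\in(0,1)$. By Cauchy--Schwarz, all the derivatives of $h^{\rm lo}$ are bounded by $C\delta^{\eps/2}$. By the Sobolev embedding,
\[
\sum_j[h^{\rm hi}]_j^2\leqslant C\|\dot h^{\rm hi}\|_{H^{\nu/2}}^2\leqslant C/\delta .
\]
Since $\vartheta\geqslant2$, we get $\mathcal N(h)\leqslant C\delta^{\eps/2}+CS^{-1/\vartheta}\delta^{-1/2}$. We conclude by taking $\delta=S^{-1/\vartheta}$.\qed

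\section{Proofs of the control lemmas}\label{app:control}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
We first recall from \cite{EPR2} that the frictionless chain is exactly controllable by a smooth force $u^*$ acting on site $1$. Each $V_i'$ is a diffeomorphism of $\R$. Given a smooth function $q_n$, the equations of the sites $n,n-1,\dots,2$ determine in turn $q_{n-1},\dots,q_1$, and the equation of site $1$ determines $u^*$. At each time, the map $(q_n,\dot q_n,\dots,q_n^{(2n-1)})\mapsto(q,p)$ is triangular and bijective. So $x$ can be joined to $x'$ by prescribing these derivatives at times $s_0$ and $2$.

Given $\Phi$, choose $u\in\mathcal C_c^\infty((s_0,2),\R^\B)$ such that $\Phi-\Phi(s_0)+\int_{s_0}^\cdot u$ is uniformly close to $e_1\int_{s_0}^\cdot u^*$. The solution of \eqref{eq:free} depends continuously on its initial point and on $\Phi+\int u$ in the uniform norm. Hence, for such a $u$, it stays bounded and ends within $\delta$ of $x'$, for all triples in a neighborhood of $(x,x',\Phi)$. Finitely many of these neighborhoods cover $\mathcal K$.
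\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:feedback}]
We combine a common quadratic Lyapunov function, as in \cite{GaKu}, with a gain which blows up at the final time, as in \cite{SWHK}.

First let $b_{il}=0$. We claim that there are a positive definite quadratic form $P_r$ and a linear form $\kappa_r$ on $\R^r$ such that $z_{r+1}=\kappa_r(z)$ implies $\frac d{dt}P_r(z)\leqslant-|z|^2$, for all $a_i\in[\Lambda^{-1},\Lambda]$. We argue by induction, starting from $P_0=0$ and $\kappa_0=0$. With $z'=(z_1,\dots,z_{r-1})$ and $e=z_r-\kappa_{r-1}(z')$,
\[
\frac d{dt}\big(P_{r-1}(z')+e^2\big)\leqslant-|z'|^2+C|e|(|z'|+|e|)+2a_r\,e\,z_{r+1}.
\]
We take $\kappa_r=-Le$ with $L$ large, and let $P_r$ be a large multiple of $P_{r-1}+e^2$.

In general, put $\lambda(t)=\lambda_0/(3-t)$ with $\lambda_0\geqslant1$, and $\hat z_i=\lambda^{r+1-i}z_i$. Choose the feedback $z_{r+1}=\kappa_r(\hat z)$, where $\hat z=(\hat z_1,\dots,\hat z_r)$. Since $\lambda\geqslant\lambda_0$ and $\dot\lambda/\lambda=\lambda/\lambda_0$,
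\[
\frac{d\hat z_i}{dt}=\lambda a_i\hat z_{i+1}+O\big(\lambda|\hat z|/\lambda_0\big).
\]
For large $\lambda_0$, $P_r(\hat z)$ is therefore non-increasing. Hence $|\hat z(t)|\leqslant C|z(2)|$, which gives both bounds.
\end{proof}

\end{document}
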